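\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bn}[1]{[\![#1]\!]}

\begin{document}

\title[Nonlinear fluctuations for anharmonic oscillators]{Nonlinear fluctuations for anharmonic oscillators with momentum exchange: from a fixed potential to the KdV scale}
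\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an infinite chain of anharmonic oscillators in equilibrium whose neighboring momenta are exchanged at random times. On the diffusive scale, let $\alpha_n$ be the intensity of the Hamiltonian dynamics and $\ve_n$ the strength of the anharmonicity. Hayashi and Olla derived stochastic Burgers equations for the phonon modes when $\alpha_n$ is constant and $\ve_n=n^{-1/2}$. We identify the limit along the critical line $\alpha_n\ve_n\asymp n^{-1/2}$ in the whole range from $\ve_n=1$ to $\ve_n=n^{-3/2}$. For a fixed potential, which need not be convex or close to harmonic, the three normal modes converge to two stochastic Burgers equations and an Ornstein--Uhlenbeck process, all independent. The viscosity of the phonons then contains an explicit Green--Kubo correction. At the other endpoint the phonons converge to independent stochastic KdV--Burgers equations, for which we prove uniqueness of stationary energy solutions. In between the limit is the stochastic Burgers equation. The proof rests on a second-order Boltzmann--Gibbs principle with an explicit corrector, and on an averaging argument for products of non-conserved fields.
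\end{abstract}

\keywords{Stochastic Burgers equation, KdV--Burgers equation, FPUT chain, Boltzmann--Gibbs principle}
\subjclass[2020]{60H15, 60K35, 82C22}
\maketitle

\section{Introduction}

The chain of Fermi, Pasta, Ulam and Tsingou \cite{FPU} is the basic model of transport in a one-dimensional Hamiltonian system. It conserves volume, momentum and energy. In equilibrium, the fluctuations of these quantities split into two \emph{phonon modes}, which travel in opposite directions at the speed of sound, and a \emph{heat mode}, which stays at rest. Nonlinear fluctuating hydrodynamics \cite{vB,Sp} describes what happens at longer times. It predicts that, for a generic potential, each phonon seen from its own frame behaves like the solution of a stochastic Burgers equation (SBE), with a coupling constant given by the equation of state.

No such statement has been proved for the deterministic chain, and it is customary to add a noise with the same three conservation laws. With a suitable noise, the linearized Euler equations were obtained for anharmonic chains in \cite{OX}. For the harmonic chain, the phonons spread diffusively \cite{KO} and the energy superdiffusively \cite{JKO}.

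Hayashi and Olla \cite{HO} obtained a nonlinear limit. Their noise exchanges neighboring momenta, their potential is $\ve_n^{-2}V(\ve_nr)$, and their generator is $n^2(\alpha_nA+S)$, where $A$ is the Hamiltonian part and $S$ the noise. Write
\[
\ve_n=n^{-\mathfrak b},\qquad \alpha_n=\alpha n^{\mathfrak c-2}.
\]
The theorem of \cite{HO} states that at $(\mathfrak b,\mathfrak c)=(1/2,2)$ the phonons converge to two uncoupled SBEs. The authors remark that the proof extends to the part $1/4<\mathfrak b<1/2$ of the critical line $\mathfrak c=\mathfrak b+3/2$. For $0<\mathfrak b\le1/4$ they conjecture an SBE limit on this line and a Gaussian limit below it. The restriction comes from the Taylor expansion of $V$, of which more and more terms matter as $\mathfrak b$ decreases.

In this article we treat the critical line for all $0\le\mathfrak b\le3/2$, together with the region below it. The limiting equations have the form
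\begin{equation}\label{eq:spde}
\partial_tu^\sigma=D_\sigma\partial_x^2u^\sigma+\kappa_\sigma\partial_x^3u^\sigma+\Lambda_\sigma\partial_x(u^\sigma)^2+\sqrt{2D_\sigma}\,\partial_x\dot W^\sigma,
\end{equation}
where $\sigma$ labels the mode, and different modes are independent. Three regimes appear.
\begin{itemize}
\item At $\mathfrak b=0$ the potential is \emph{fixed}, and $\alpha_n\asymp n^{-1/2}$ is the usual weak asymmetry. The phonons solve SBEs with the thermodynamic coupling constant, and the heat mode is Gaussian. The phonon viscosity is explicit. It is strictly larger than in the harmonic chain for every anharmonic $V$.
\item For $0<\mathfrak b<3/2$ the phonons solve SBEs with the harmonic viscosity. This includes the range conjectured in \cite{HO}, and $\ve_n$ may vanish arbitrarily slowly. It also includes $\mathfrak b>1/2$, where the number of exchanges per bond and per unit of Hamiltonian time tends to zero.
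\item At $\mathfrak b=3/2$ the Hamiltonian flow runs for the KdV time $n^3$. The dispersion of the lattice survives, and the limit is the stochastic KdV--Burgers equation.
\end{itemize}
The strongly asymmetric problem $\alpha_n=\ve_n=1$ is not addressed here.

Derivations of the SBE from weakly asymmetric dynamics go back to \cite{BG}. We use energy solutions, which were introduced in \cite{GJ,GuJ} and shown to be unique in \cite{GP18}. For the Bernardin--Stoltz chain, the SBE was derived for the exponential potential in \cite{ABGS} and for perturbations of the harmonic one in \cite{GH}. Lattice gases with two conservation laws are treated in \cite{CGMO,CCGO,DS}. In those models the noise moves all the variables, whereas here it leaves the positions untouched. The stochastic KdV--Burgers equation was studied on the torus in \cite{Ri}, with a smoothed noise. Our uniqueness proof for \eqref{eq:spde} adapts the generator method of \cite{GP20,GPP}. The antisymmetric linear terms allowed in \cite{GPP} must be controlled by the dissipation, which is not the case for $\partial_x^3$.

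The main step of our proof does not expand the potential. We solve a first-order ordinary differential equation (the Stein equation of the Gibbs measure) for the non-conserved part of the force. The solution yields a corrector, which writes the current as the sum of a term in the range of the generator, a quadratic field and a small error. Such decompositions are the principle of Varadhan's non-gradient method \cite{Va}. The triangular averages in our corrector come from \cite{GJS}, and the idea of applying $A$ to them in order to reach the positions comes from \cite{HO}. For a fixed potential the quadratic field still contains non-conserved quantities. We remove them by applying the generator to a product of two correctors.

Section~\ref{sec:model} contains the model and the theorem. Section~\ref{sec:mart} gives the martingale decomposition and computes its coefficients. It relies on the Boltzmann--Gibbs principle of Section~\ref{sec:bg}. Sections~\ref{sec:rl} and~\ref{sec:fast} eliminate the fields with a wrong velocity and the non-conserved fields. Tightness and the identification of the limit are the subject of Sections~\ref{sec:tight} and~\ref{sec:ident}. Energy solutions are defined and shown to be unique in Appendix~\ref{app:energy}. The other two appendices contain elementary estimates.

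\subsection*{Notation}
We write $a\lesssim b$ if $a\le Cb$ for all large $n$. The constant may depend on the data of the model, the test functions, the time horizon $T$ and the order of the moment considered. It never depends on $n$ or on the block parameters $\ell$ and $\delta$. Expectation under the Gibbs measure $\nu_n$ is denoted by $\av\cdot$, and $\bar f=f-\av f$. For a function $\Phi$ of time and of the configuration, $\|\Phi\|_q=\sup_t\|\Phi(t,\cdot)\|_{L^q(\nu_n)}$, and $\Phi=O(a)$ means that $\|\Phi\|_q\lesssim a$ for \emph{every} $q<\infty$. The value of $\Phi$ along the process is $\Phi_t$, and $\int_0^t\Phi$ stands for $\int_0^t\Phi_s\,ds$. A sequence of processes is \emph{$C$-tight} if it is tight in the Skorohod topology and all its limit points are continuous.

\section{Model and Result}\label{sec:model}

\subsection{Microscopic Dynamics}
The configuration consists of the stretches $r_j$ and the momenta $p_j$, $j\in\mathbb Z$. The potential is
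\[
U(r)=\ve_n^{-2}V(\ve_nr).
\]
Here and below the dependence on $n$ is often left implicit.

\begin{assumption}\label{asm:V}
The function $V\in C^2(\R)$ satisfies $\liminf_{|r|\to\infty}\operatorname{sgn}(r)V'(r)>0$, and one of the following holds.
\begin{itemize}
\item[(F)] \emph{Fixed potential:} $\ve_n=1$, and $\int|V'|^qe^{-V}dr<\infty$ for all $q\ge1$.
\item[(W)] \emph{Weak anharmonicity:} $0<\ve_n\to0$, $V\in C^4(\R)$, $V(0)=0$, $V''(0)>0$, $rV'(r)>0$ for $r\ne0$, and $|V^{(4)}(r)|\le Ce^{C|r|}$. In this case we set $c_k=V^{(k)}(0)$.
\end{itemize}
\end{assumption}

Case (F) contains every confining polynomial, including double wells. Both cases contain the single-well FPUT potentials and the Toda potential $e^{-r}+r-1$. The conditions on the sign of $V'$ and on its size at infinity are not among the hypotheses of \cite{HO}.

The generator is $L_n=n^2(\alpha_nA+S)$, where $\alpha_n,\gamma>0$ and
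\[
A=\sum_j\Big((p_j-p_{j-1})\partial_{r_j}+\big(U'(r_{j+1})-U'(r_j)\big)\partial_{p_j}\Big),\qquad S=\frac\gamma2\sum_k\nabla_k .
\]
Here $\nabla_k\Phi$ is the increment of $\Phi$ when $p_k$ and $p_{k+1}$ are exchanged.

\begin{assumption}\label{asm:scale}
As $n\to\infty$,
\[
\omega:=n\alpha_n\to\infty,\qquad \lambda_n:=\sqrt n\,\alpha_n\ve_n\to\lambda\in[0,\infty),\qquad \alpha_n/n\to\kappa\in[0,\infty).
\]
\end{assumption}

\subsection{Equilibrium Measures}
Let $e=p^2/2+U(r)$, and let $\nu_n$ be the product probability measure with marginals proportional to $\exp(-e)\,dr\,dp$. Unit temperature is only a normalization, and so is zero tension in case (F). Indeed, inverse temperature $\beta$ and tension $\tau$ reduce to this setting when $(r,p)$ is multiplied by $\sqrt\beta$ and $V$ is replaced by $\beta V(r/\sqrt\beta)-\sqrt\beta\tau r$.

The exchanges occur at the jumps of independent Poisson clocks $N^k$ of rate $\gamma n^2/2$. We work with any solution of the equations of motion that has the following two properties. First, its law at each time is $\nu_n$. Second, the clocks are Poisson in the filtration generated by the solution and the clocks, and this remains true after time is reversed at any $T$. The reversed process solves the equations with $-\alpha_n$ in place of $\alpha_n$. On a finite ring both properties hold, because for each realization of the clocks the flow is a bijection preserving $\nu_n$. The ring dynamics are tight by stationarity, and any limit point is such a solution on $\mathbb Z$. Uniqueness of the infinite dynamics is not needed.

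For a family $m=(m_k)_{k\in\mathbb Z}$ of functions of time and of the configuration, set
\[
\bn m_q^2=\sup_t\sum_k\|m_k(t,\cdot)\|_{L^q(\nu_n)}^2,\qquad
\mathcal M_t[m]=\sum_k\int_0^t(m_k)_{s-}\Big(dN^k_s-\frac{\gamma n^2}2ds\Big).
\]
With $\cD=\partial_t+L_n$, Dynkin's formula reads
\begin{equation}\label{eq:dynkin}
\Phi_t=\Phi_0+\int_0^t\cD\Phi+\mathcal M_t[\nabla\Phi].
\end{equation}
We apply it to series of local $C^1$ functions with rapidly decreasing coefficients, to which it extends by truncation. We call $h=\sum_kh_k$ \emph{odd} if each $h_k$ changes sign when $p_k$ and $p_{k+1}$ are exchanged. In that case $\bn h_q$ refers to the family $(h_k)$. The next lemma is proved in Appendix~\ref{app:aux}. Its second part is a form of the Kipnis--Varadhan inequality, see \cite[Lemma 2.4]{KLO}.

\begin{lemma}\label{lem:kv}
Let $0\le s\le t\le T$.
\begin{itemize}
\item[(i)] $\E|\mathcal M_t[m]-\mathcal M_s[m]|^2\lesssim(t-s)n^2\bn m_2^2$. If $\bn m_4\lesssim1/n$, then $\mathcal M[m]$ is $C$-tight and bounded in $L^4$.
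\item[(ii)] If $h$ is odd, then $\E|\int_s^th|^2\lesssim(t-s)n^{-2}\bn h_2^2$. If also $\bn h_4\lesssim n$, then $\int_0^\cdot h$ is $C$-tight.
\item[(iii)] Suppose that $\Phi=O(n^{-a})$, $\|\cD\Phi\|_2\lesssim n^{C}$ and $\bn{\nabla\Phi}_4\lesssim1/n$, for some $a,C>0$. Then $\sup_{t\le T}|\Phi_t|\to0$ in probability.
\end{itemize}
\end{lemma}

\subsection{Main Result}
Put $\chi=p^2-1$. Let $\cH\subset L^2(\nu_n)$ be the Hilbert space of one-site functions $f=f^r(r)+f^p(p)$, where $f^r$ is centered and $f^p$ is a linear combination of $p$ and $\chi$. Let $\Pi$ be the orthogonal projection of $\cH$ onto the span of the conserved quantities $\bar r,p,\bar e$, and let $\cH_\perp=\ker\Pi$. Integration by parts gives $\av{U'}=0$, $\av{U'r}=1$ and $\av{U'e}=0$. Hence we may define $c>0$, $b\in\R$ and $w\in\cH_\perp$ by
\[
\pi:=\Pi U'=c^2\bar r+b\bar e,\qquad c^2=\av{U'\pi}=\av{\pi^2},\qquad w=U'-\pi .
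\]
The \emph{normal modes}
\[
\xi^{\pm}=\frac1{\sqrt2}\Big(\frac\pi c\pm p\Big),\qquad \xi^0=\frac{\bar e}{\av{\bar e^2}^{1/2}}
\]
form an orthonormal basis of the range of $\Pi$. For $f\in\cH$ and $\varphi\in\cS(\R)$, define
\[
Y(f;\varphi)=\frac1{\sqrt n}\sum_j\Big(f^r(r_j)\,\varphi\big(\tfrac{j-1/2}n\big)+f^p(p_j)\,\varphi\big(\tfrac jn\big)\Big).
\]
Each spring is thus located halfway between its two particles. The recentered fluctuation fields are
\[
\cX^{\sigma,n}_t(\varphi)=Y\big(\xi^\sigma;\varphi(\cdot+v_\sigma t)\big)_t,\qquad v_\sigma=\sigma c\,\omega,\qquad\sigma\in\Sigma,
\]
where $\Sigma=\{-1,0,1\}$ in case (F) and $\Sigma=\{-1,1\}$ in case (W).

Two more objects enter the coefficients. For $f\in\cH_\perp$ let
\begin{equation}\label{eq:F}
F_f(r)=e^{U(r)}\int_{-\infty}^rf^r(s)e^{-U(s)}ds,\qquad\text{so that}\quad F_f'-U'F_f=f^r .
\end{equation}
Next, the Gibbs measures proportional to $\exp(-\beta(e-\tau r))$, with $(\beta,\tau)$ near $(1,0)$, are smoothly parametrized by their mean stretch $\mathsf r$ and mean energy $\mathsf e$. The \emph{isentrope} is the curve $d\mathsf e/d\mathsf r=\tau$ through $\nu_n$. We denote by $\tau''$ the second derivative of $\tau$ with respect to $\mathsf r$ along this curve, at $\nu_n$.

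\begin{theorem}\label{thm:main}
Under Assumptions~\ref{asm:V} and~\ref{asm:scale}, for every $T>0$, the fields $(\cX^{\sigma,n})_{\sigma\in\Sigma}$ converge in distribution in $D([0,T],\cS'(\R)^\Sigma)$ to a family $(u^\sigma)_{\sigma\in\Sigma}$ of independent processes. Each $u^\sigma$ is the stationary energy solution of \eqref{eq:spde}, which is unique in law. In case {\rm(F)} the coefficients are $\kappa_\sigma=0$ and
\begin{equation}\label{eq:coefF}
D_\pm=\frac\gamma4\Big(1+\frac{b^2}{2c^2}+\av{F_w^2}\Big),\qquad
\Lambda_\pm=\pm\frac{\lambda\tau''}{4\sqrt2\,c^2},\qquad
D_0=\frac{\gamma}{4\av{\bar e^2}},\qquad\Lambda_0=0 .
\end{equation}
In case {\rm(W)} they are
\begin{equation}\label{eq:coefW}
D_\pm=\frac\gamma4,\qquad\Lambda_\pm=\pm\frac{\lambda c_3}{4\sqrt2\,c_2},\qquad\kappa_\pm=\pm\frac{\kappa\sqrt{c_2}}{24}.
\end{equation}
\end{theorem}

\begin{remark}
For power laws, Assumption~\ref{asm:scale} says that $1<\mathfrak c\le\min(\mathfrak b+3/2,3)$. We have $\lambda>0$ exactly on the critical line, and $\kappa>0$ exactly when $\mathfrak c=3$. Below the critical line the limit is therefore Gaussian. For $\mathfrak c\le1$ the frames of the modes no longer separate, and for $\mathfrak c>3$ the coefficient of the dispersion diverges.
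\end{remark}

\begin{remark}
The first two terms of $D_\pm$ in \eqref{eq:coefF} come from the direct action of the noise on the momentum and on the kinetic energy. The third is a bulk viscosity, produced by the relaxation of the non-conserved part $w$ of the force. It vanishes only if $w=0$. This forces $b=0$ and $V'=c^2\bar r$, that is, a harmonic potential.
\end{remark}

\begin{remark}
In case (W), the field of $\sqrt{c_2}\,r_{j+1}\pm p_j$ used in \cite{HO}, taken in our frame, is $\sqrt2\,\cX^{\pm,n}+O(\ve_n+1/n)$. For $\ve_n=n^{-\mathfrak b}$ the difference vanishes uniformly in time by Lemma~\ref{lem:kv}(iii). Hence the theorem also holds for that field, with coupling constant $\pm\lambda c_3/(8c_2)$. There is no linear drift in \eqref{eq:spde} because we use the exact speed of sound. Laplace's method gives
\[
c=\Big(\av{\bar r^2}-\frac{\av{\bar r\bar e}^2}{\av{\bar e^2}}\Big)^{-1/2}=\sqrt{c_2}+\frac{2c_2c_4-3c_3^2}{8c_2^{5/2}}\,\ve_n^2+o(\ve_n^2),
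\]
and at $\mathfrak b=1/2$ the second term produces a drift in the harmonic frame. Our coupling constant agrees with the one stated in \cite{HO} when $c_2=1$, and our drift agrees with theirs when $c_3=0$. In general the values differ. No result of \cite{HO} is used below.
\end{remark}

\subsection{Some equilibrium relations}
For $f\in\cH_\perp$ we have $f^p=a_f\chi$ for a number $a_f$. In particular $a_w=-b/2$. Let $H_f$ be the centered primitive of $F_f$. We call $f$, which may depend on $n$, \emph{regular} if it is continuous and $f=O(1)$. The following lemma is proved in Appendix~\ref{app:static}.

\begin{lemma}\label{lem:static}
\begin{itemize}
\item[(i)] The functions $r,U,U'$ and $\xi^\sigma$ are regular. For $f\in\cH_\perp$ and $2\le q<\infty$ we have $\|F_f\|_q+\|H_f\|_q\lesssim\|f\|_q$ and $\|F_f'\|_q\lesssim\|f\|_{2q}$.
\item[(ii)] For $f,g\in\cH_\perp$ we have $\av{F_f}=0$, $\av{F_f'}=a_f$ and $\av{gH_f}=-\av{F_gF_f}$.
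\item[(iii)] In case {\rm(W)} we have $U'=c_2\bar r+O(\ve_n)$, $w=O(\ve_n)$, $c^2=c_2+O(\ve_n^2)$, and
\[
b=\frac{c_3\ve_n}{2c_2}+O(\ve_n^2),\qquad F_w=-\frac{c_3\ve_n}{4c_2}\,\bar r+O(\ve_n^2),\qquad\overline{F_w'}=O(\ve_n^2).
\]
\end{itemize}
\end{lemma}

Let $\theta_\pm=b/(\sqrt2c)$ and $\theta_0=\av{\bar e^2}^{-1/2}$ be the coefficients of $\bar e$ in the normal modes. In both cases $w/\ve_n$ is regular and $\theta_\sigma/\ve_n$ is bounded for $\sigma\in\Sigma$. To a regular $f\in\cH_\perp$ we associate the tensor
\[
\mathsf q_f=-F_f\otimes U'-\overline{F_f'}\otimes\chi+a_f\,p\otimes p\in\cH\otimes\cH .
\]
The scalar product of $\cH\otimes\cH$ is denoted by $(\cdot,\cdot)$.

\begin{lemma}\label{lem:thermo}
In case {\rm(F)}, $(\mathsf q_w,\pi\otimes\pi)=(\tau''-bc^2)/2$.
\end{lemma}

\begin{proof}
Let $E$ be the Gibbs expectation along the isentrope. The derivative in $\mathsf r$ of its logarithmic density at $\nu_n$ lies in the span of $\bar r$ and $\bar e$. It has scalar product $1$ with $\bar r$ and $0$ with $\bar e$, so it equals $\pi$. Thus $\frac d{d\mathsf r}E[g]=\av{g\pi}$ at $\nu_n$. Since $E[U']=\tau$, we get $\mathsf e''=\tau'=c^2$ there.

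Integration by parts gives $E[F_w(U'-\tau)]=E[p^2]E[F_w']$. As $w=F_w'-U'F_w+\av{F_w'}\chi$, it follows that
\[
E[w]=-E[F_w]\,E[U']-E[\overline{F_w'}]\,E[\chi].
\]
All four factors vanish at $\nu_n$, so the second derivative of the right-hand side is $2(\mathsf q_w,\pi\otimes\pi)$. The left-hand side is $\tau-c^2\mathsf r-b\mathsf e$ plus a constant, and its second derivative is $\tau''-bc^2$.
\end{proof}

\section{Martingale decomposition}\label{sec:mart}

From here to Section~\ref{sec:tight} we fix $\sigma\in\Sigma$, and \emph{all test functions move with velocity $v_\sigma$}. That is, inside $Y$ and the other microscopic sums, $\varphi$ stands for $\varphi(\cdot+z+v_\sigma t)$. Its value at $j/n$ is written $\varphi_j$, so that $\partial_t\varphi_j=v_\sigma\varphi_j'$. All estimates are uniform in the shift $z$, which is zero except when we reverse time. Moments of sums are bounded by the inequality
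\begin{equation}\label{eq:burk}
\Big\|\sum_j\zeta_j\Big\|_{L^q}^2\le C(q)\sum_j\|\zeta_j\|_{L^q}^2,\qquad q\ge2,
\end{equation}
which holds for martingale differences in increasing or decreasing order of $j$ (Burkholder's inequality).

For a one-site function $g$ we write $g_j=g(r_j,p_j)$. Given an integer $1\le\ell\le n$, let $\overrightarrow g_j=\ell^{-1}\sum_{i=1}^\ell g_{j+i}$ and $\overleftarrow g_j=\ell^{-1}\sum_{i=1}^\ell g_{j-i}$. Define
\[
Q^\ell(f\otimes g;\varphi)=\sum_j\varphi_jf_j\overrightarrow g_j,\qquad
J(\varphi)=\frac1{\sqrt n}\sum_j\varphi_jU'_j\,\frac{p_{j-1}+p_j}2,
\]
and extend $Q^\ell$ linearly in the tensor. The momentum part of $\xi^\sigma$ is $\xi^{\sigma,p}=\sigma p/\sqrt2+\theta_\sigma\chi/2$. We set
\begin{gather*}
d^\sigma=\frac\gamma2\Big(\xi^{\sigma,p}+\frac{\sigma^2c}{\sqrt2}H_w\Big),\qquad
\mathsf q^\sigma=\frac1{\ve_n}\Big(\frac\sigma{\sqrt2}\mathsf q_w+\theta_\sigma U'\otimes p\Big),\qquad
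\kappa_\sigma^n=\frac{\sigma c\alpha_n}{24n},\\
\eta^\sigma_k=\xi^{\sigma,p}_{k+1}-\xi^{\sigma,p}_k+\frac\sigma{\sqrt2}F_w(r_{k+1})(p_{k+1}-p_k),\qquad
M^{\sigma,n}(\varphi)=\mathcal M\big[(-n^{-3/2}\varphi_k'\eta_k^\sigma)_k\big].
\end{gather*}

\begin{lemma}\label{lem:decomp}
For every $1\le\ell\le n$,
\begin{equation}\label{eq:decomp}
\begin{split}
\cX_t^{\sigma,n}(\varphi)=\cX_0^{\sigma,n}(\varphi)&+\int_0^t\Big(Y(d^\sigma;\varphi'')-\kappa^n_\sigma Y(\xi^\sigma;\varphi''')-\lambda_nQ^\ell(\mathsf q^\sigma;\varphi')\Big)+M^{\sigma,n}_t(\varphi)\\
&+G_0-G_t+\int_0^t(h+R)+\mathcal M_t[m].
\end{split}
\end{equation}
Here $G$ is given by \eqref{eq:G} below, $h$ is odd, and
\[
G=O\Big(\frac1\omega+\frac1{\sqrt n}\Big),\qquad
\bn h_4^2\lesssim n\ell+\frac{n^2}\ell,\qquad
R=O\Big(\sqrt{\frac\ell n}+\frac{\sqrt n}\ell\Big),\qquad
\bn m_4\lesssim\frac1{n\sqrt\ell}.
\]
\end{lemma}

\subsection{Action of the generator}
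We first compute the evolution of an arbitrary mode $\mu$ in the frame of the mode $\sigma$.

\begin{lemma}\label{lem:gen}
For $\mu\in\Sigma$, let $W^\mu(\varphi)=\frac\mu{\sqrt2}Y(w;\varphi)+\theta_\mu J(\varphi)$. Then
\[
\cD Y(\xi^\mu;\varphi)=(\sigma-\mu)c\,\omega Y(\xi^\mu;\varphi')-\omega W^\mu(\varphi')+\frac\gamma2Y(\xi^{\mu,p};\varphi'')-\kappa_\mu^nY(\xi^\mu;\varphi''')+O(n^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $\partial^n\varphi(x)=n\big(\varphi(x+\frac1{2n})-\varphi(x-\frac1{2n})\big)$. Summation by parts gives the exact identities
\[
nAY(\bar r;\varphi)=-Y(p;\partial^n\varphi),\qquad nAY(p;\varphi)=-Y(U';\partial^n\varphi),
\]
and
\[
nAY(\bar e;\varphi)=-\sqrt n\sum_jU_j'\big(p_j(\varphi_j-\varphi_{j-1/2})+p_{j-1}(\varphi_{j-1/2}-\varphi_{j-1})\big)=-J(\varphi')+O(1/n).
\]
For $\mu=\pm1$ we have $\xi^\mu=(c\bar r+\mu p)/\sqrt2+\theta_\mu\bar e$ and $(cp+\mu U')/\sqrt2=\mu c\,\xi^\mu+\mu w/\sqrt2$. Therefore, for all $\mu\in\Sigma$,
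\[
nAY(\xi^\mu;\varphi)=-\mu cY(\xi^\mu;\partial^n\varphi)-W^\mu(\varphi')+O(\ve_n/n).
\]
Multiply by $\omega$, and use that $\partial^n\varphi=\varphi'+\varphi'''/(24n^2)$ up to a term of order $n^{-4}$ in $\cS(\R)$. The total error is $O(\alpha_n\ve_n+\alpha_nn^{-3})=O(n^{-1/2})$. Finally, $n^2SY(\xi^\mu;\varphi)=\frac\gamma2Y(\xi^{\mu,p};\varphi'')+O(n^{-2})$ and $\partial_tY(\xi^\mu;\varphi)=\sigma c\,\omega Y(\xi^\mu;\varphi')$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
We use the corrector $Z$ and Proposition~\ref{prop:bg} of the next section, which does not depend on the present lemma. Let
\begin{equation}\label{eq:G}
G=\frac\sigma{\sqrt2\,\omega}Z(w;\varphi').
\end{equation}
Apply \eqref{eq:bg} to $Y(w/\ve_n;\varphi')$ and to $J(\varphi')$. Since $\omega\ve_n=\lambda_n\sqrt n$, we get
\[
\omega W^\sigma(\varphi')=L_nG+\lambda_nQ^\ell(\mathsf q^\sigma;\varphi')-h+O(\sqrt n/\ell),\qquad
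\bn h_4^2\lesssim\omega^2\ve_n^2\Big(\ell+\frac1{\alpha_n^2\ell}\Big)\lesssim n\ell+\frac{n^2}\ell .
\]
By \eqref{eq:Zsize}, $G=O(\omega^{-1}+\sqrt\ell/n)$ and
\[
\partial_tG=\frac{\sigma^2c}{\sqrt2}Z(w;\varphi'')=\frac\gamma2\,\frac{\sigma^2c}{\sqrt2}Y(H_w;\varphi'')+O(\sqrt{\ell/n}).
\]
These identities and Lemma~\ref{lem:gen} with $\mu=\sigma$ show that $\cD(Y(\xi^\sigma;\varphi)+G)$ is the sum of the two integrands in \eqref{eq:decomp}. Moreover, $\nabla_kY(\xi^\sigma;\varphi)=n^{-1/2}(\varphi_k-\varphi_{k+1})(\xi^{\sigma,p}_{k+1}-\xi^{\sigma,p}_k)$. Together with \eqref{eq:Zgrad}, this gives
\[
\nabla_k\big(Y(\xi^\sigma;\varphi)+G\big)=-n^{-3/2}\varphi_k'\eta^\sigma_k+m_k,\qquad\bn m_4\lesssim n^{-2}+n^{-1}\ell^{-1/2}.
\]
It remains to apply \eqref{eq:dynkin} to $Y(\xi^\sigma;\varphi)+G$.
\end{proof}

\subsection{Identification of the coefficients}
We will see in Section~\ref{sec:rl} that only the components of $d^\sigma$ and $\mathsf q^\sigma$ along the mode $\sigma$ contribute to the limit. Let $\cH_\Sigma$ be the span of the $\xi^\mu$, $\mu\in\Sigma$.

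\begin{lemma}\label{lem:coef}
With the constants of Theorem~\ref{thm:main},
\[
\av{d^\sigma\xi^\sigma}=\frac\gamma4\av{(\eta_0^\sigma)^2}\to D_\sigma,\qquad
\lambda_n(\mathsf q^\sigma,\xi^\sigma\otimes\xi^\sigma)\to\Lambda_\sigma,\qquad\kappa_\sigma^n\to\kappa_\sigma .
\]
In case {\rm(W)}, $d^\sigma$ and $\mathsf q^\sigma$ are bounded and lie within $O(\ve_n)$ of $\cH_\Sigma$ and $\cH_\Sigma\otimes\cH_\Sigma$ respectively.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:static}(ii), $\av{H_w\pi}=\av{H_wU'}-\av{H_ww}=\av{F_w}+\av{F_w^2}=\av{F_w^2}$. Also $\av{(\xi^{\sigma,p})^2}=(\sigma^2+\theta_\sigma^2)/2$. Hence
\[
\av{d^\sigma\xi^\sigma}=\frac\gamma4\big(\sigma^2+\theta_\sigma^2+\sigma^2\av{F_w^2}\big).
\]
This equals $\frac\gamma4\av{(\eta^\sigma_0)^2}$ because $F_w$ is centered, and it converges to $D_\sigma$.

In case (F), for $\sigma=\pm1$, Lemma~\ref{lem:thermo} gives
\[
(\mathsf q_w,\xi^\sigma\otimes\xi^\sigma)=\frac{\tau''-bc^2}{4c^2}-\frac b4,\qquad
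\theta_\sigma(U'\otimes p,\xi^\sigma\otimes\xi^\sigma)=\frac{\sigma b}{2\sqrt2}.
\]
Thus $(\mathsf q^\sigma,\xi^\sigma\otimes\xi^\sigma)=\sigma\tau''/(4\sqrt2c^2)$. For $\sigma=0$ the scalar product vanishes since $\av{p\,\xi^0}=0$.

In case (W), Lemma~\ref{lem:static}(iii) gives $d^\sigma=\gamma\sigma p/(2\sqrt2)+O(\ve_n)$ and
\[
\mathsf q^\sigma=\frac{c_3}{4\sqrt2\,c_2}\big(\sigma c_2\,\bar r\otimes\bar r-\sigma\,p\otimes p+2\sqrt{c_2}\,\bar r\otimes p\big)+O(\ve_n).
\]
The claims follow from $\sqrt{c_2}\,\bar r=(\xi^++\xi^-)/\sqrt2+O(\ve_n)$ and $p=(\xi^+-\xi^-)/\sqrt2$. The limit of $\kappa_\sigma^n$ is immediate in both cases.
\end{proof}

\section{The second-order Boltzmann--Gibbs principle}\label{sec:bg}

Let $\psi_i=1-i/\ell$ and $P_j=\sum_{i=0}^{\ell-1}\psi_ip_{j+i}$. The \emph{corrector} of a regular $f\in\cH_\perp$ is
\begin{equation}\label{eq:Z}
Z(f;\varphi)=\frac1{\sqrt n}\sum_j\varphi_j\Big(\frac\gamma2H_f(r_j)+\alpha_nF_f(r_j)P_j\Big).
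\end{equation}

\begin{proposition}\label{prop:bg}
Let $1\le\ell\le n$. Let $(W,Z,\mathsf q)$ be either $(Y(f;\varphi),Z(f;\varphi),\mathsf q_f)$ with $f\in\cH_\perp$ regular, or $(J(\varphi),0,U'\otimes p)$. Then there is an odd $h$ such that
\begin{equation}\label{eq:bg}
W=\frac1{\omega^2}L_nZ+\frac1{\sqrt n}Q^\ell(\mathsf q;\varphi)+h+O(1/\ell),\qquad\bn h_4^2\lesssim\ell+\frac1{\alpha_n^2\ell}.
\end{equation}
Moreover, $Q^\ell(\mathsf q;\varphi)=O(\sqrt{n/\ell})$, and
\begin{align}
Z(f;\varphi)&=\frac\gamma2Y(H_f;\varphi)+O(\alpha_n\sqrt\ell),\label{eq:Zsize}\\
\nabla_kZ(f;\varphi)&=-\frac{\alpha_n}{\sqrt n}\varphi_{k+1}F_f(r_{k+1})(p_{k+1}-p_k)+y_k,\qquad\bn y_4\lesssim\frac{\alpha_n}{\sqrt\ell}.\label{eq:Zgrad}
\end{align}
\end{proposition}

The proof uses the following one-block estimate for functions of the momenta, in the spirit of \cite{GJS,HO}.

\begin{lemma}[One-block estimate]\label{lem:ob}
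Let $g\in\{p,\chi\}$. Let $\zeta_j$ be the translates of a local function $\zeta_0=O(1)$. Assume that they are independent and centered, either under $\nu_n$ or conditionally on the momenta. If $\zeta_j$ does not depend on $(p_i)_{i\ge j}$, then
\[
h=n^{-1/2}\sum_j\varphi_j\zeta_j(g_j-\overrightarrow g_j)
\]
is odd, with $\bn h_4^2\lesssim\ell$. If instead $\zeta_j$ does not depend on $(p_i)_{i<j}$, the same holds with $g_{j-1}-\overleftarrow g_{j-1}$ in place of $g_j-\overrightarrow g_j$.
\end{lemma}

\begin{proof}
For any sequence $g$,
\begin{equation}\label{eq:tri}
g_j-\overrightarrow g_j=\sum_{i=0}^{\ell-1}\psi_i(g_{j+i}-g_{j+i+1}).
\end{equation}
So $h=\sum_kh_k$ with $h_k=n^{-1/2}(g_k-g_{k+1})\sum_{i=0}^{\ell-1}\psi_i\varphi_{k-i}\zeta_{k-i}$. The last sum involves neither $p_k$ nor $p_{k+1}$, hence $h$ is odd. By \eqref{eq:burk}, $\|h_k\|_{L^4}^2\lesssim n^{-1}\sum_{i=0}^{\ell-1}\varphi_{k-i}^2$, and we sum over $k$. The second assertion is the mirror image of the first.
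\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bg}]
The observable $J(\varphi)-n^{-1/2}\sum_j\varphi_jU_j'p_j$ is odd, with $\bn\cdot_4\lesssim1$. Thus \eqref{eq:bg} for $J$ follows from Lemma~\ref{lem:ob} with $\zeta_j=U_j'$.

Now let $W=Y(f;\varphi)$, and write $F=F_f$, $H=H_f$. By \eqref{eq:tri}, $AP_j=\overrightarrow{U'}_j-U_j'$. Furthermore,
\begin{equation}\label{eq:gradP}
\nabla_kP_j=\big(-\mathbf 1_{k=j-1}+\ell^{-1}\mathbf 1_{j\le k<j+\ell}\big)(p_{k+1}-p_k),
\end{equation}
so that $SP_j=\frac\gamma2\big(p_{j-1}-p_j+(p_{j+\ell}-p_j)/\ell\big)$. Since $AH_j=F_j(p_j-p_{j-1})$, the two terms containing $F_j(p_j-p_{j-1})$ cancel in $L_nZ$, and
\begin{equation}\label{eq:LZ}
\frac1{\omega^2}L_nZ=\frac1{\sqrt n}\sum_j\varphi_jA(F_jP_j)+\frac\gamma{2\alpha_n\ell\sqrt n}\sum_k(p_{k+1}-p_k)\sum_{j=k-\ell+1}^k\varphi_jF_j .
\end{equation}
The last term is odd. As $F$ is centered, it satisfies $\bn\cdot_4^2\lesssim1/(\alpha_n^2\ell)$.

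Next,
\[
A(F_jP_j)=F_j'(p_j-p_{j-1})(P_j-p_j)+F_j'p_j^2-F_j'p_{j-1}p_j-F_jU_j'+F_j\overrightarrow{U'}_j .
\]
By \eqref{eq:F} and $\av{F'}=a_f$, we have $F'p^2-FU'=f+\overline{F'}\chi$. Hence
\begin{equation}\label{eq:key}
f_j=A(F_jP_j)-F_j\overrightarrow{U'}_j-\overline{F'_j}\,\chi_j+F_j'p_{j-1}p_j-F_j'(p_j-p_{j-1})(P_j-p_j).
\end{equation}
Multiply by $n^{-1/2}\varphi_j$ and sum over $j$. The left-hand side becomes $W+O(1/n)$. The first term on the right is given by \eqref{eq:LZ}, and the second is already part of $n^{-1/2}Q^\ell(\mathsf q_f;\varphi)$. Each of the following steps produces an odd error with $\bn\cdot_4^2\lesssim\ell$.
\begin{itemize}
\item The last term is itself such an error, because $P_j-p_j=O(\sqrt\ell)$ depends on neither $p_{j-1}$ nor $p_j$.
\item Lemma~\ref{lem:ob} replaces $\overline{F_j'}\chi_j$ by $\overline{F_j'}\overrightarrow\chi_j$.
\item With $\zeta_j=F_j'p_{j-1}$, it replaces $F_j'p_{j-1}p_j$ by $a_fp_{j-1}\overrightarrow p_j+\overline{F_j'}p_{j-1}\overrightarrow p_j$.
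\item With $\zeta_j=\overline{F_j'}\overrightarrow p_j$, its second part replaces $\overline{F_j'}p_{j-1}\overrightarrow p_j$ by $\overline{F_j'}\overleftarrow p_{j-1}\overrightarrow p_j$.
\end{itemize}
Finally, \eqref{eq:burk} gives
\[
\frac1{\sqrt n}\sum_j\varphi_j\overline{F_j'}\,\overleftarrow p_{j-1}\overrightarrow p_j=O(1/\ell),\qquad
\frac1{\sqrt n}\sum_jp_j\big(\varphi_{j+1}\overrightarrow p_{j+1}-\varphi_j\overrightarrow p_j\big)=O(1/\ell).
\]
The first bound removes the cubic term, and the second turns $p_{j-1}\overrightarrow p_j$ into $p_j\overrightarrow p_j$. This proves \eqref{eq:bg}.

The bound on $Q^\ell$ and \eqref{eq:Zsize} follow from \eqref{eq:burk}. In \eqref{eq:Zsize} the shift by half a lattice step costs $O(1/n)$, and $1/n\lesssim\alpha_n$. Formula \eqref{eq:Zgrad} follows from \eqref{eq:gradP} and \eqref{eq:burk}.
\end{proof}

\section{Riemann--Lebesgue Estimates}\label{sec:rl}

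We call $\Theta$ \emph{negligible} if $\int_0^t\Theta\to0$ in $L^2$ for every $t$. If $\Theta$ is negligible, so is $\Theta-\av\Theta$. For $0<\delta\le1$ let
\[
K_\delta^\varphi(x,y)=\delta^{-1}\varphi'(x)\mathbf 1_{(0,\delta]}(y-x).
\]
By a \emph{kernel} we mean a finite linear combination of such functions and of products $\varphi\otimes\tilde\varphi$ of Schwartz functions. Kernels move with velocity $v_\sigma$ in both variables. Define
\[
\mathcal Q(f\otimes g;K)=\frac1n\sum_{j\ne k}K\big(\tfrac jn,\tfrac kn\big)f_jg_k ,
\]
and extend this by linearity and continuity to $\cH\otimes\cH$. Independence and the convergence of Riemann sums give
\begin{equation}\label{eq:cont}
\limsup_n\sup_{\|f\|=1}\|Y(f;\varphi)\|_2\le\|\varphi\|_{L^2(\R)},\qquad
\limsup_n\sup_{\|\mathsf q\|=1}\|\mathcal Q(\mathsf q;K)\|_2\le\sqrt2\,\|K\|_{L^2(\R^2)} .
\end{equation}
For regular $f,g\in\cH$, the diagonal terms of a product of two fields have variance of order $1/n$. Hence
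\begin{equation}\label{eq:wick}
\overline{Y(f;\varphi)Y(g;\tilde\varphi)}=\mathcal Q(f\otimes g;\varphi\otimes\tilde\varphi)+\Theta,\qquad\|\Theta\|_2\lesssim n^{-1/2}.
\end{equation}
Note also that
\begin{equation}\label{eq:QQ}
Q^\ell(\mathsf q;\varphi')=\frac{\delta n}\ell\,\mathcal Q(\mathsf q;K_\delta^\varphi)\qquad\text{when }\ell=\lfloor\delta n\rfloor .
\end{equation}

\begin{proposition}\label{prop:avg}
For every test function $\varphi$ and every kernel $K$, the observables $Y(d^\sigma-D_\sigma\xi^\sigma;\varphi)$ and $\mathcal Q(\lambda_n\mathsf q^\sigma-\Lambda_\sigma\xi^\sigma\otimes\xi^\sigma;K)$ are negligible.
\end{proposition}

The proposition rests on two lemmas. The first is proved in Section~\ref{sec:fast}, without using the second.

\begin{lemma}[Non-conserved fields]\label{lem:fast}
Assume {\rm(F)}.
\begin{itemize}
\item[(i)] Let $W$ be as in Proposition~\ref{prop:bg}. Then $W$ and $W\,Y(\xi^\mu;\tilde\varphi)$ are negligible for all $\mu\in\Sigma$.
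\item[(ii)] If $f\in\cH_\perp$, and if $\mathsf q\in\cH\otimes\cH$ is orthogonal to $\cH_\Sigma\otimes\cH_\Sigma$, then $Y(f;\varphi)$ and $\mathcal Q(\mathsf q;K)$ are negligible.
\end{itemize}
\end{lemma}

\begin{lemma}[Fields with wrong velocity]\label{lem:rl}
Let $\mu,\mu'\in\Sigma$. If $\mu\ne\sigma$, then $Y(\xi^\mu;\varphi)$ is negligible. If $(\mu,\mu')\ne(\sigma,\sigma)$, then $\mathcal Q(\xi^\mu\otimes\xi^{\mu'};K)$ is negligible.
\end{lemma}

Statements of this second type appear in \cite{CGMO,HO,CCGO}. We prove both lemmas with the product rule
\[
\cD(\Phi\Psi)=\Phi\,\cD\Psi+\Psi\,\cD\Phi+\Gamma(\Phi,\Psi),\qquad\Gamma(\Phi,\Psi)=\frac{\gamma n^2}2\sum_k\nabla_k\Phi\,\nabla_k\Psi .
\]
Suppose that $\Phi,\Psi=O(1)$. H\"older's inequality, \eqref{eq:dynkin} and Lemma~\ref{lem:kv}(i) give
\begin{equation}\label{eq:prod}
\|\Gamma(\Phi,\Psi)\|_2\lesssim n^2\bn{\nabla\Phi}_4\bn{\nabla\Psi}_4,\qquad
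\Big\|\int_0^t\cD(\Phi\Psi)\Big\|_{L^2}\lesssim1+n\bn{\nabla\Phi}_4+n\bn{\nabla\Psi}_4 .
\end{equation}
Note that $\bn{\nabla Y(\xi^\mu;\varphi)}_4\lesssim1/n$.

\begin{proof}[Proof of Lemma~\ref{lem:rl}]
Take $\Phi=Y(\xi^\mu;\varphi)$ and $\Psi=Y(\xi^{\mu'};\tilde\varphi)$. By \eqref{eq:prod}, $\omega^{-1}(\Psi\cD\Phi+\Phi\cD\Psi)$ is negligible. We expand it with Lemma~\ref{lem:gen}. The products $W^\mu(\varphi')\Psi$ and $W^{\mu'}(\tilde\varphi')\Phi$ are negligible: in case (F) by Lemma~\ref{lem:fast}(i), and in case (W) because they are $O(\ve_n)$. After centering, \eqref{eq:wick} shows that $\mathcal Q(\xi^\mu\otimes\xi^{\mu'};K)$ is negligible for
\[
K=\big((\sigma-\mu)\partial_x+(\sigma-\mu')\partial_y\big)(\varphi\otimes\tilde\varphi).
\]
Let $(\mu,\mu')\ne(\sigma,\sigma)$. A function in $L^2(\R^2)$ orthogonal to all these kernels has its Fourier transform supported on a line, so it vanishes. The kernels therefore span a dense subspace, and \eqref{eq:cont} extends the conclusion to every kernel. The same argument with $\Psi=1$ shows that $(\sigma-\mu)Y(\xi^\mu;\varphi')$ is negligible, and derivatives are dense in $L^2(\R)$.
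\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
We may replace $d^\sigma$ and $\mathsf q^\sigma$ by their projections onto $\cH_\Sigma$ and $\cH_\Sigma\otimes\cH_\Sigma$. This follows from Lemma~\ref{lem:fast}(ii) in case (F), and from Lemma~\ref{lem:coef} and \eqref{eq:cont} in case (W). Expand the projections in the normal modes. Lemma~\ref{lem:rl} removes every term except those along $\xi^\sigma$ and $\xi^\sigma\otimes\xi^\sigma$, whose coefficients are given by Lemma~\ref{lem:coef}.
\end{proof}

\section{Relaxation of the Non-conserved Fields}\label{sec:fast}

Here we prove Lemma~\ref{lem:fast}. We are in case (F), so $\cH=\cH_\Sigma\oplus\cH_\perp$ does not depend on $n$, and $1/n\ll\alpha_n\lesssim n^{-1/2}$. Regular elements are dense in $\cH$, and applying $1-\Pi$ shows that they are dense in $\cH_\perp$.

We now use the corrector on the shorter scale $\ell=\lceil1/\alpha_n\rceil$. With this choice $Z=O(1)$ and $\omega^{-2}\partial_tZ=O(1/\omega)$. Proposition~\ref{prop:bg} gives
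\begin{equation}\label{eq:bg1}
W=\omega^{-2}\cD Z+h+O(\alpha_n^{1/2}+\omega^{-1}),\qquad\bn h_4\lesssim\alpha_n^{-1/2},\qquad\bn{\nabla Z}_4\lesssim\alpha_n .
\end{equation}

\begin{lemma}\label{lem:mult}
Suppose that $\Phi=O(1)$ and $\bn{\nabla\Phi}_4\lesssim\alpha_n$. Then the following observables are negligible:
\[
(W-\omega^{-2}\cD Z)\Phi\qquad\text{and}\qquad W\Phi+\omega^{-2}\big(Z\,\cD\Phi+\Gamma(Z,\Phi)\big).
\]
\end{lemma}

\begin{proof}
Write
\[
h\Phi=\sum_kh_k\big(\Phi+\tfrac12\nabla_k\Phi\big)-\frac12\sum_kh_k\nabla_k\Phi .
\]
The function $\Phi+\frac12\nabla_k\Phi$ is invariant under the exchange of $p_k$ and $p_{k+1}$, and its $L^4$ norm is at most that of $\Phi$. So the first sum is odd, with $\bn\cdot_2\lesssim\alpha_n^{-1/2}\ll n$, and it is negligible by Lemma~\ref{lem:kv}(ii). The second sum has $L^2$ norm at most $\bn h_4\bn{\nabla\Phi}_4\lesssim\alpha_n^{1/2}$. With \eqref{eq:bg1} this proves the first claim. The two observables in the statement differ by $\omega^{-2}\cD(Z\Phi)$. By \eqref{eq:prod}, its time integral has $L^2$ norm $\lesssim\omega^{-2}(1+n\alpha_n)\to0$.
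\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fast}]
Take $\Phi=1$ or $\Phi=Y(\xi^\mu;\tilde\varphi)$ in Lemma~\ref{lem:mult}. Then $\cD\Phi=O(\omega)$ by Lemma~\ref{lem:gen}, and $\|\Gamma(Z,\Phi)\|_2\lesssim\omega$ by \eqref{eq:prod}. This proves (i). By \eqref{eq:wick}, \eqref{eq:cont} and density, it also proves (ii) for $Y(f;\varphi)$, and for $\mathsf q$ in $\cH_\perp\otimes\cH_\Sigma$ or in $\cH_\Sigma\otimes\cH_\perp$.

It remains to treat $\cH_\perp\otimes\cH_\perp$. Let $f,g\in\cH_\perp$ be regular, and put
\[
W=Y(f;\varphi),\quad Z=Z(f;\varphi),\quad\tilde W=Y(g;\tilde\varphi),\quad\tilde Z=Z(g;\tilde\varphi).
\]
Apply the second claim of Lemma~\ref{lem:mult} to $W$ with $\Phi=\tilde Z$, and the first claim to $\tilde W$ with $\Phi=Z$. Adding the two, we find that
\[
W\tilde Z+Z\tilde W+\omega^{-2}\Gamma(Z,\tilde Z)
\]
is negligible. By \eqref{eq:Zgrad}, up to an error of order $\ell^{-1/2}$ in $L^2$, the last term equals
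\[
\frac\gamma{2n}\sum_k\varphi_{k+1}\tilde\varphi_{k+1}(F_fF_g)(r_{k+1})(p_{k+1}-p_k)^2 .
\]
This sum has variance of order $1/n$, so the term disappears after centering. By \eqref{eq:Zsize} and \eqref{eq:wick}, we conclude that $\mathcal Q(f\otimes H_g+H_f\otimes g;\varphi\otimes\tilde\varphi)$ is negligible.

Define $B:\cH_\perp\to\cH_\perp$ by $Bf=-(1-\Pi)H_f$. Mixed tensors have already been treated, so $\mathcal Q(\mathsf q;\varphi\otimes\tilde\varphi)$ is negligible for
\[
\mathsf q=(B\otimes1+1\otimes B)(f\otimes g).
\]
By Lemma~\ref{lem:static}, $B$ is bounded and $\av{g\,Bf}=\av{F_gF_f}$. Hence $B$ is self-adjoint and non-negative. It is also injective: if $F_f=0$, then $f=a_f\chi$ and $a_f=\av{F_f'}=0$. Therefore $B\otimes1+1\otimes B$ is bounded, self-adjoint and injective on $\cH_\perp\otimes\cH_\perp$, and so it has dense range. The tensors $\mathsf q$ above thus span a dense subspace of $\cH_\perp\otimes\cH_\perp$, and \eqref{eq:cont} completes the proof.
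\end{proof}

\section{Tightness}\label{sec:tight}

\begin{lemma}\label{lem:tight}
For every $\sigma\in\Sigma$ and $\varphi\in\cS(\R)$, the sequences $M^{\sigma,n}(\varphi)$ and $\cX^{\sigma,n}(\varphi)$ are $C$-tight.
\end{lemma}

\begin{proof}
We use \eqref{eq:decomp} with $\ell=n$. The initial value is bounded in $L^2$. The two martingales are $C$-tight by Lemma~\ref{lem:kv}(i), and $\int_0^\cdot h$ is $C$-tight by Lemma~\ref{lem:kv}(ii). The other integrands are bounded in $L^2$, so their integrals are $C$-tight by the Cauchy--Schwarz inequality.

Finally, split $G=G^1+G^2$ according to the two terms of \eqref{eq:Z}. The first part depends only on the stretches, so its martingale in \eqref{eq:dynkin} is zero. We have $G^1=O(1/\omega)$, $\partial_tG^1=O(1)$ and
\[
L_nG^1=\frac{\sigma\gamma\sqrt n}{2\sqrt2}\sum_j\varphi_j'F_w(r_j)(p_j-p_{j-1}).
\]
This is odd with $\bn\cdot_4\lesssim n$, so $G^1$ is $C$-tight. The second part satisfies $G^2=O(n^{-1/2})$ and, by \eqref{eq:Zgrad}, $\bn{\nabla G^2}_4\lesssim1/n$. Since $\alpha_n\lesssim n$, the norm $\|\cD G^2\|_2$ grows at most polynomially. By Lemma~\ref{lem:kv}(iii), $G^2$ vanishes uniformly on $[0,T]$ in probability.
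\end{proof}

By Mitoma's theorem \cite[Theorem 4.1]{Mi}, a sequence in $D([0,T],\cS'(\R))$ is tight as soon as its evaluations at each test function are tight. Hence $\cX^n=(\cX^{\sigma,n})_{\sigma\in\Sigma}$ is tight, and its limit points are continuous.

\section{Identification of the limit points}\label{sec:ident}

Take a subsequence along which $\cX^n$ converges, on every bounded time interval, to a process $u=(u^\sigma_t)_{\sigma\in\Sigma,\,t\ge0}$. We check that $u$ satisfies Definition~\ref{def:energy}. The normal modes are regular and orthonormal. By Lyapunov's central limit theorem, the $u_t^\sigma$ are therefore independent standard white noises for each $t$. This is condition (1).

\subsection{Martingale Part}
Given finitely many test functions, we may assume that the martingales $M^{\sigma,n}(\varphi)$ converge jointly with $\cX^n$ to continuous processes $M^\sigma(\varphi)$. The predictable covariation of $M^{\sigma,n}(\varphi)$ and $M^{\mu,n}(\tilde\varphi)$ has time derivative
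\[
\frac\gamma{2n}\sum_k\varphi'\big(\tfrac kn+v_\sigma t\big)\,\tilde\varphi'\big(\tfrac kn+v_\mu t\big)\,\eta_k^\sigma\eta_k^\mu .
\]
Its variance is of order $1/n$, and its mean is bounded. If $\mu=\sigma$, the mean converges to $2D_\sigma\int\varphi'\tilde\varphi'dx$ by Lemma~\ref{lem:coef}. If $\mu\ne\sigma$, it converges to $0$ for $t>0$, because $|v_\sigma-v_\mu|\to\infty$. The martingales are bounded in $L^4$. Hence their limits are martingales in the filtration that they generate together with $u$, and the limits have the covariations \eqref{eq:bracket}.

\subsection{Drift Part}
Fix $0<\delta\le1$ and $s<t\le T$, and take $\ell=\lfloor\delta n\rfloor$ in \eqref{eq:decomp}. By Lemma~\ref{lem:kv}, the increment over $[s,t]$ of the second line of \eqref{eq:decomp} has second moment at most $C\delta(t-s)+o(1)$. For a kernel $K$ let
\[
\mathcal E^n_t(K)=\cX_t^{\sigma,n}(\varphi)-\int_0^t\cX_{t'}^{\sigma,n}(D_\sigma\varphi''-\kappa_\sigma\varphi''')\,dt'+\Lambda_\sigma\int_0^t\mathcal Q(\xi^\sigma\otimes\xi^\sigma;K)-M_t^{\sigma,n}(\varphi).
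\]
Proposition~\ref{prop:avg} and \eqref{eq:QQ} give
\[
\limsup_n\E\big|\mathcal E^n_t(K_\delta^\varphi)-\mathcal E^n_s(K_\delta^\varphi)\big|^2\le C\delta(t-s).
\]
Let $K$ be a finite sum of products of Schwartz functions. By \eqref{eq:cont}, replacing $K_\delta^\varphi$ by $K$ costs asymptotically at most $C\|K-K^\varphi_\delta\|_{L^2(\R^2)}$ in $L^2$ norm. By \eqref{eq:wick}, $\int_0^t\mathcal Q(\xi^\sigma\otimes\xi^\sigma;K)$ converges, jointly with the other terms, to $\int_0^tI^\sigma(K)(u_{t'})dt'$, where $I^\sigma$ is the double Wiener integral of Appendix~\ref{app:energy}.

Apply Fatou's lemma, and then let $K\to K_\delta^\varphi$ in $L^2(\R^2)$. This gives \eqref{eq:EC} for the process $\mathcal B$ defined by \eqref{eq:weak}. Letting $\delta\to0$ shows that $\mathcal B$, and hence $M^\sigma(\varphi)$, is adapted to the completed filtration of $u$. Condition (2) follows.

\subsection{Time Reversal}
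The chain reversed at time $T$ is a solution with $-\alpha_n$ in place of $\alpha_n$. The process $\cX^{\sigma,n}_{T-t}$ is its field of $\xi^\sigma$, with velocity $-v_\sigma$ and shift $z=v_\sigma T$. All our identities hold for either sign of $\alpha_n$, and all our bounds hold with $|\alpha_n|$ and $|\omega|$, uniformly in $z$. The change of sign reverses $\kappa_\sigma$ and $\Lambda_\sigma$ and preserves $D_\sigma$. The covariations of different modes vanish as before, since $|v_\sigma-v_\mu|(T-t)\to\infty$ for $t<T$. This proves condition (3).

By Proposition~\ref{prop:unique}, the law of $u$ does not depend on the subsequence, and its components are independent. The proof of Theorem~\ref{thm:main} is complete. \qed

\appendix

\section{Stationary Energy Solutions of the Stochastic KdV--Burgers Equation}\label{app:energy}

Let $\Sigma$ be a finite set, and let $D_\sigma>0$ and $\kappa_\sigma,\Lambda_\sigma\in\R$. Let $\mathsf m$ be the law of independent standard white noises $(u^\sigma)_{\sigma\in\Sigma}$ on $\R$. For $K\in L^2(\R^2)$, the double Wiener integral $I^\sigma(K)\in L^2(\mathsf m)$ is the continuous linear extension of $I^\sigma(\varphi\otimes\tilde\varphi)=u^\sigma(\varphi)u^\sigma(\tilde\varphi)-\int\varphi\tilde\varphi\,dx$. Increments are written $X_{s,t}=X_t-X_s$. The next definition follows \cite{GJ,GuJ,GP18}.

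\begin{definition}\label{def:energy}
A continuous $\cS'(\R)^\Sigma$-valued process $(u_t)_{t\ge0}$ is a \emph{stationary energy solution} of the system \eqref{eq:spde} if the following conditions hold.
\begin{enumerate}
\item For every $t$, the law of $u_t$ is $\mathsf m$.
\item For all $\sigma\in\Sigma$ and $\varphi\in\cS(\R)$,
\begin{equation}\label{eq:weak}
u_t^\sigma(\varphi)=u_0^\sigma(\varphi)+\int_0^tu_s^\sigma(D_\sigma\varphi''-\kappa_\sigma\varphi''')\,ds+\mathcal B_t+M_t^\sigma(\varphi).
\end{equation}
Here the $M^\sigma(\varphi)$ are continuous martingales in the completed filtration of $u$, starting at zero, with
\begin{equation}\label{eq:bracket}
\langle M^\sigma(\varphi),M^\mu(\tilde\varphi)\rangle_t=2D_\sigma t\,\mathbf 1_{\sigma=\mu}\int\varphi'\tilde\varphi'\,dx .
\end{equation}
Moreover, with $\mathcal B^\delta_t=-\Lambda_\sigma\int_0^tI^\sigma(K_\delta^\varphi)(u_s)\,ds$,
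\begin{equation}\label{eq:EC}
\E\big|\mathcal B_{s,t}-\mathcal B^\delta_{s,t}\big|^2\le C(T,\varphi)\,\delta\,(t-s),\qquad0\le s<t\le T,\quad0<\delta\le1 .
\end{equation}
\item For every $T$, the process $(u_{T-t})_{t\le T}$ satisfies (2) with $-\kappa_\sigma,-\Lambda_\sigma$ in place of $\kappa_\sigma,\Lambda_\sigma$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:unique}
The law of a stationary energy solution is determined by the coefficients, and its components are independent. A component with $\kappa_\sigma=0$ is the energy solution of the SBE in the sense of \cite{GP18}.
\end{proposition}

\begin{proof}
We follow the scheme of \cite{GP20,GPP}. The dispersion is handled by a Fourier truncation in Step 3.

Let $\mathcal P$ be the space of polynomials $\Psi=P(u^{\sigma_1}(\varphi_1),\dots,u^{\sigma_d}(\varphi_d))$. Let $\cL_0$ and $\cL_1$ act on the kernels of the $m$-th Wiener chaos as $\sum_{i\le m}D_{\sigma_i}\partial_{x_i}^2$ and $-\sum_{i\le m}\kappa_{\sigma_i}\partial_{x_i}^3$ respectively. On $\mathcal P$, the sum $\cL_0+\cL_1$ is the generator of the linear equation. The operator $\cL_0$ is symmetric and $\cL_1$ is antisymmetric. In this proof $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\mathsf m)$, and $\mathfrak H_{\pm1}$ are the mutually dual completions of $\mathcal P$ in the norms $\|\Psi\|_{\pm1}=\|(1-\cL_0)^{\pm1/2}\Psi\|_{L^2(\mathsf m)}$. Put
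\[
\mathcal G^\delta\Psi=-\sum_i\Lambda_{\sigma_i}\,\partial_iP\;I^{\sigma_i}(K_\delta^{\varphi_i}).
\]

\emph{Step 1: the nonlinear part of the generator.} Let $\mathsf D^\sigma_x$ be the Malliavin derivative. For $\Phi\in\mathcal P$, Gaussian integration by parts gives
\[
\langle\partial_iP\,I^\sigma(K),\Phi\rangle=\iint K(x,y)\,E_{\mathsf m}\big[\mathsf D_x^\sigma\mathsf D_y^\sigma(\Phi\,\partial_iP)\big]\,dx\,dy .
\]
Only finitely many chaoses of $\Phi$ contribute. By the Leibniz rule, the expectation has $H^1(\R^2)$ norm at most $C(\Psi)\|\Phi\|_1$. By the trace theorem, the distribution $\varphi'(x)\delta_0(y-x)$ belongs to $H^{-1}(\R^2)$, and its mollifications $K_\delta^\varphi$ converge to it in that space. Hence $\mathcal G^\delta\Psi$ converges in $\mathfrak H_{-1}$ to a limit $\mathcal G\Psi$.

Expanding with the Leibniz rule, and writing $\mathsf D_x$ for $\mathsf D_x^\sigma$, we obtain
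\begin{align*}
\langle\mathcal G\Psi,\Phi\rangle
&=-\sum_\sigma\Lambda_\sigma E_{\mathsf m}\int\Big(\mathsf D_x^2\Phi\;\partial_x(\mathsf D_x\Psi)+\mathsf D_x\Phi\;\partial_x(\mathsf D_x^2\Psi)+\tfrac13\Phi\;\partial_x(\mathsf D_x^3\Psi)\Big)dx\\
&=\sum_\sigma\Lambda_\sigma E_{\mathsf m}\int\Big(\mathsf D_x^2\Psi\;\partial_x(\mathsf D_x\Phi)-\mathsf D_x^2\Phi\;\partial_x(\mathsf D_x\Psi)\Big)dx .
\end{align*}
So $\mathcal G$ is antisymmetric, and it connects the $m$-th chaos only to the chaoses $m\pm1$. We have $E_{\mathsf m}\int|\partial_x\mathsf D_x\Psi|^2dx\le C\|\Psi\|_1^2$. For $\Phi$ in the chaos $m+1$, the trace theorem gives
\[
E_{\mathsf m}\int|\mathsf D_x^2\Phi|^2dx\le CE_{\mathsf m}\|\mathsf D\mathsf D\Phi\|_{H^1(\R^2)}^2\le C(m+1)^2\|\Phi\|_1^2 .
\]
Thus, for $\Psi$ in the chaos $m$ and $\Phi$ in the chaos $m+1$,
\begin{equation}\label{eq:sector}
|\langle\mathcal G\Psi,\Phi\rangle|\le C(m+1)\|\Psi\|_1\|\Phi\|_1 .
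\end{equation}
In particular, on each chaos $\mathcal G$ extends continuously from $\mathfrak H_1$ to $\mathfrak H_{-1}$. Let $\cL=\cL_0+\cL_1+\mathcal G$.

\emph{Step 2: It\^o's formula.} Let $u$ be a solution, and let $t-s\le1$. Clearly $\|\mathcal B^\delta_{s,t}\|_{L^2}\le C\delta^{-1/2}(t-s)$. Taking $\delta=(t-s)^{1/2}$ in \eqref{eq:EC} gives $\|\mathcal B_{s,t}\|_{L^2}\le C(t-s)^{3/4}$, so $\mathcal B$ has zero quadratic variation. The same bound holds for $\mathcal B-\mathcal B^\delta$, uniformly in $\delta$: use \eqref{eq:EC} if $\delta\le(t-s)^{1/2}$, and the triangle inequality otherwise. Interpolating with \eqref{eq:EC}, we get
\[
\|(\mathcal B-\mathcal B^\delta)_{s,t}\|_{L^2}\le C\delta^{1/6}(t-s)^{2/3}.
\]
The path $t\mapsto u_t^\sigma(\varphi)$ is $1/2$-H\"older in $L^2$ and has Gaussian marginals. By H\"older's inequality, $t\mapsto\partial_iP(u_t)$ is $2/5$-H\"older in $L^2$. Since $2/5+2/3>1$, Young's integration theorem applies to the product $L^2\times L^2\to L^1$. It shows that the Riemann sums of $\int\partial_iP\,d\mathcal B$ converge in $L^1$, and that their limit is $\lim_{\delta\to0}\int\partial_iP\,d\mathcal B^\delta$. It\^o's formula for processes with finite quadratic variation \cite{Fo} now yields
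\begin{equation}\label{eq:ito}
\Psi(u_t)-\Psi(u_0)=\int_0^t(\cL_0+\cL_1)\Psi(u_s)\,ds+\lim_{\delta\to0}\int_0^t\mathcal G^\delta\Psi(u_s)\,ds+M_t^\Psi .
\end{equation}
Here $M^\Psi$ is a martingale with $\E|M_t^\Psi|^2=2t\langle\Psi,-\cL_0\Psi\rangle$.

Add to \eqref{eq:ito} the same formula for the process reversed at $t$. The terms with $\cL_1$ and $\mathcal G^\delta$ cancel, and $-2\int_0^t\cL_0\Psi(u_s)ds$ is the sum of the two martingale terms. Since $(1-\cL_0)\mathcal P$ is dense in $L^2(\mathsf m)$, it follows that
\begin{equation}\label{eq:itotrick}
\E\Big|\int_0^t\Theta(u_s)\,ds\Big|^2\le C(t+t^2)\|\Theta\|_{-1}^2,\qquad\Theta\in L^2(\mathsf m).
\end{equation}
The time integral therefore extends to a continuous map $\mathcal I_t:\mathfrak H_{-1}\to L^2$. By Step 1 and \eqref{eq:ito}, $\Psi(u_t)-\mathcal I_t(\cL\Psi)$ is a martingale for every $\Psi\in\mathcal P$.

\emph{Step 3: for $\zeta>0$, the space $(\zeta-\cL)\mathcal P$ is dense in $\mathfrak H_{-1}$.} Let $\Phi\in\mathfrak H_1$, with chaos components $\Phi_m$, satisfy $\langle(\zeta-\cL)\Psi,\Phi\rangle=0$ for all $\Psi\in\mathcal P$. By continuity this holds for every $\Psi$ in the $m$-th chaos whose kernel is in $H^3$. Choose for $\Psi$ the truncation of $\Phi_m$ to a ball in Fourier space. Since $\cL_1$ is an antisymmetric Fourier multiplier, $\langle\cL_1\Psi,\Phi\rangle=\langle\cL_1\Psi,\Psi\rangle=0$. Letting the radius tend to infinity gives
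\[
a_m:=\langle(\zeta-\cL_0)\Phi_m,\Phi_m\rangle=j_m-j_{m-1},\qquad j_m:=\langle\mathcal G\Phi_m,\Phi_{m+1}\rangle,\quad j_{-1}=0 .
\]
By \eqref{eq:sector}, $\sum_{m\le N}a_m=j_N\le C(\zeta)(N+1)(a_N+a_{N+1})$. As $\sum_ma_m<\infty$, the right-hand side tends to zero along a subsequence. Hence $\Phi=0$.

\emph{Step 4: uniqueness.} Let $\Theta$ be a bounded continuous cylinder function. Choose $\Psi_k\in\mathcal P$, independently of $u$, such that $(\zeta-\cL)\Psi_k\to\Theta$ in $\mathfrak H_{-1}$. On $\mathcal P$ we have $\langle(\zeta-\cL)\Psi,\Psi\rangle\ge\min(\zeta,1)\|\Psi\|_1^2$, so $\Psi_k$ converges in $\mathfrak H_1$ to some $\Psi_\zeta$. By Step 2,
\[
\Psi_\zeta(u_t)-\int_0^t(\zeta\Psi_\zeta-\Theta)(u_s)\,ds
\]
is a martingale. Let $\Xi$ be a bounded function of $(u_{s_1},\dots,u_{s_k})$, where $s_1<\dots<s_k=s$. The function $y(t)=\E[\Xi\,\Psi_\zeta(u_{s+t})]$ is bounded and solves $y'=\zeta y-\E[\Xi\,\Theta(u_{s+t})]$. Hence
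\[
\int_0^\infty e^{-\zeta t}\,\E[\Xi\,\Theta(u_{s+t})]\,dt=\E[\Xi\,\Psi_\zeta(u_s)],\qquad\zeta>0 .
\]
By uniqueness of Laplace transforms, the $k$-time distributions of $u$ determine its $(k+1)$-time distributions. The one-time distribution is $\mathsf m$, so the law of $u$ is unique.

\emph{Step 5: the remaining assertions.} Each component of $u$ is a solution of its own scalar equation. Independent copies of the components form a solution of the system, so by uniqueness the components of $u$ are independent.

Finally, let $\kappa_\sigma=0$ and $\iota_\delta=\delta^{-1}\mathbf 1_{(0,\delta]}$. The definition in \cite{GP18} requires white noise marginals, the forward and backward decompositions with a drift of zero quadratic variation, and
\[
\mathcal B_t=-\Lambda_\sigma\lim_{\delta\to0}\int_0^t\!\!\int u_s^\sigma(\iota_\delta(\cdot-x))^2\varphi'(x)\,dx\,ds .
\]
Only this formula remains to be checked. Since $\int\varphi'dx=0$, the inner integral is $I^\sigma$ of the convolution of $\varphi'(x)\delta_0(y-x)$ with $\iota_\delta\otimes\iota_\delta$. This kernel has the same limit in $H^{-1}(\R^2)$ as $K_\delta^\varphi$, so the formula follows from \eqref{eq:EC} and \eqref{eq:itotrick}.
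\end{proof}

\section{Proof of Lemma~\ref{lem:static}}\label{app:static}

(i) In case (W) there is $a>0$ with $|V'(r)|\ge a\min(|r|,1)$, so that $\operatorname{sgn}(r)U'(r)\ge a\min(|r|,1/\ve_n)$. Also $U\to c_2r^2/2$ locally uniformly. It follows that $\av{e^{C|r|}}\lesssim1$ for every $C$. Taylor's formula then gives
\begin{equation}\label{eq:taylor}
U=\tfrac12c_2r^2+O(\ve_n),\qquad U'=c_2r+\tfrac12c_3\ve_nr^2+O(\ve_n^2).
\end{equation}
The Gram matrix of $(\bar r,p,\bar e)$ converges to $\operatorname{diag}(1/c_2,1,1)$. Hence $\Pi$ is bounded on $L^q$, $q\ge2$, uniformly for large $n$, and the functions listed in (i) are regular. In case (F) their regularity is immediate.

In both cases there are $a,C>0$, independent of $n$, such that
\[
U(s)-U(r)\ge a|s-r|-C\qquad\text{if }0\le r\le s\text{ or }s\le r\le0 .
\]
Since $f^r$ is centered, $F_f(r)=-e^{U(r)}\int_r^\infty f^re^{-U}ds$. For $r\ge0$ we therefore have
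\begin{align*}
|F_f(r)|e^{-U(r)/q}&\le C\int_r^\infty e^{-a(1-1/q)(s-r)}|f^r(s)|e^{-U(s)/q}ds,\\
|H_f(r)-H_f(0)|e^{-U(r)/q}&\le C\int_0^re^{-a(r-s)/q}|F_f(s)|e^{-U(s)/q}ds .
\end{align*}
The symmetric bounds hold for $r\le0$. Young's convolution inequality gives the estimates on $F_f$ and $H_f$. The estimate on $F_f'$ follows from \eqref{eq:F} and H\"older's inequality.

(ii) Let $y$ be an absolutely continuous function of $r$ with $y,y'\in L^2(\nu_n)$. Both $F_fye^{-U}$ and its derivative $(f^ry+F_fy')e^{-U}$ are integrable. Hence $\av{fy}=-\av{F_fy'}$. The choice $y=r$ gives $\av{F_f}=0$, and $y=H_g$ gives the last identity of (ii). The choice $y=U$ gives
\[
0=\av{f\bar e}=-\av{F_fU'}+a_f,
\]
and $\av{F_fU'}=\av{F_f'}$ by \eqref{eq:F}.

(iii) Let $g=U'\bar r-p^2$. Integration by parts shows that $g\in\cH_\perp$, and $F_g=-\bar r$. From $\av{U'}=0$ and \eqref{eq:taylor} we get $\av r=O(\ve_n)$, and then $g+2\bar e=2c_2\overline{r^2}+O(\ve_n)$. Therefore
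\[
U'=c_2\bar r+\frac{c_3\ve_n}{4c_2}(g+2\bar e)+O(\ve_n^2).
\]
Applying $\Pi$ gives the expansions of $c^2$ and $b$. Applying $1-\Pi$ gives $w=\frac{c_3\ve_n}{4c_2}g+O(\ve_n^2)$. Part (i), applied to this last remainder, gives the expansions of $F_w$ and $F_w'$. \qed

\section{Auxiliary Estimates}\label{app:aux}

\begin{proof}[Proof of Lemma~\ref{lem:kv}]
(i) The predictable bracket of $\mathcal M[m]$ is $\frac{\gamma n^2}2\int_0^t\sum_km_k^2$, which gives the first bound. If $\bn m_4\lesssim1/n$, its time derivative is bounded in $L^2$, so the brackets are $C$-tight. Square integrable martingales that start at zero and have $C$-tight brackets are tight \cite[Theorem VI.4.13]{JS}. The expected sum of the fourth powers of the jumps is at most $CTn^2\bn m_4^4\lesssim n^{-2}$. Hence the limit points are continuous, and the Burkholder--Rosenthal inequality gives the bound in $L^4$.

(ii) Let $\widehat{\mathcal M}[h]$ be the martingale built from $(h_k(T-\cdot))_k$ and from the process reversed at $T$. At a jump of $N^k$, the values of $h_k$ before and after the jump are opposite. The jump terms of the two martingales therefore cancel, and only the compensators remain. For each $t$, almost surely,
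\[
\mathcal M_t[h]+\widehat{\mathcal M}_T[h]-\widehat{\mathcal M}_{T-t}[h]=-\gamma n^2\int_0^th .
\]
Both claims follow from (i), applied to $m=h/n^2$ in each direction of time.

(iii) Take a grid of mesh $\Delta=n^{-2C-1}$ in $[0,T]$. The maximum of $|\Phi_t|$ over the grid tends to zero in probability, by a union bound with a sufficiently high moment. Between two grid points we use \eqref{eq:dynkin}. The drift varies by at most $\Delta^{1/2}(\int_0^T|\cD\Phi|^2)^{1/2}$, which tends to zero in $L^2$. The largest oscillation of the martingale over an interval of length $\Delta$ tends to zero in probability, because it is $C$-tight by (i).
\end{proof}

\end{document}
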